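\documentclass[a4paper,12pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}[1]{\operatorname{Mod}(#1)}
\newcommand{\mg}{\mathcal M_g}
\newcommand{\J}{\mathcal J}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sm}{\smallsetminus}

\title{Eigenspaces of Dehn twists and families of abelian varieties over the moduli space of curves}
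\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem, initiated by Farb, of determining the holomorphic maps from the moduli space $\mg$ of curves to the moduli space $\mathcal A_h$ of principally polarized abelian varieties. The answer was known for $h\le 2g-1$. For $g\ge6$ and $h\le 3^{g-3}$, we show that every such map is the Jacobian tensored with a positive definite unimodular lattice, times a constant factor. Up to isogeny and isotrivial factors, we classify the families of abelian varieties over $\mg$ in the larger range $h\le (g+75)3^{g-7}$. Both ranges are optimal up to an absolute constant factor. The proof iterates the analysis of eigenspaces of Dehn twists used by Korkmaz and Kasahara. When $3$ divides $g$, Morita's crossed homomorphism gives a family of dimension $(2g-2)3^g$ that does not come from the Jacobian even after a finite base change.
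\end{abstract}

\tableofcontents

\section{Introduction}

The Jacobian attaches an abelian variety to a compact Riemann surface, holomorphically in moduli. It is natural to ask what other constructions of this kind exist. Farb \cite{farb} proved, for $g\ge3$ and $h\le g$, that the period map is the only nonconstant holomorphic map of orbifolds $\mg\to\mathcal A_h$. His starting point was the classification of linear representations of the mapping class group up to dimension $2g$, due to Franks--Handel \cite{fh} and Korkmaz \cite{korkmaz}.

Kasahara \cite{kasahara} extended that classification to dimension $2g+1$. Kaufmann--Salter--Zhang--Zhong \cite{kszz} reached dimension $3g-3$ and proposed extending Farb's theorem to larger $h$. Recently Morris \cite{morris} classified the maps $\mg\to\mathcal A_h$ for $h\le 2g-1$: a nonconstant one is the Jacobian times a fixed abelian variety. To our knowledge this is the largest range in the literature. Zhong \cite{zhong} studies rigidity of the period map on certain finite covers. For further work on representations see \cite{brevidelli,dimrig}, and for an exponential range in the analogous problem on homomorphisms between mapping class groups see De Pool \cite{depool}.

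In this paper we solve the problem in a range exponential in $g$, and show that this range cannot be enlarged by more than a constant factor. We follow the method of \cite{korkmaz,kasahara}, which regards an eigenspace of a Dehn twist as a representation of the complementary subsurface. There, the action of the subsurface is controlled because the dimension is small. Here it is controlled by Hodge theory, which forces unitarity, and this allows us to repeat the step once for every handle. What remains at the end is a representation of dimension at most $2g+1$, to which Kasahara's classification applies.

\subsection{Statement of the classification result}

\subsubsection*{Setting}
Let $S$ be a closed oriented surface of genus $g$, let $\M S$ be its mapping class group, and let $H=H_1(S;\Z)$. We regard $\mg$ as the orbifold quotient of Teichm\"uller space by $\M S$.

A \emph{family of dimension $h$} over $\mg$ consists of a lattice $L$ of rank $2h$ with a nondegenerate integral alternating form $Q$, an action of $\M S$ on $(L,Q)$, and an equivariant holomorphic map from Teichm\"uller space to the Siegel space of $(L_\R,Q)$. Equivalently, it is a polarized variation of $\Z$-Hodge structure of type $\{(-1,0),(0,-1)\}$, or a family of polarized abelian varieties. The family is \emph{principal} if $Q$ is unimodular. Principal families are the same as holomorphic maps of orbifolds $\mg\to\mathcal A_h$.

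We call $L_\Q$ the \emph{monodromy representation}. It is semisimple, and its isotypic components are subvariations \cite{deligne,schmid}. Two families are \emph{isogenous} if their rational variations are isomorphic. A family is \emph{isotrivial} if its map to Siegel space is constant. This happens exactly when the monodromy is finite.

\subsubsection*{Tensor construction}
Let $\J$ be the family of Jacobians, for which $L=H$. If $\Lambda$ is a lattice with a positive definite integral symmetric form, then $H\otimes\Lambda$ with the product form defines a family $\J\otimes\Lambda$ of dimension $g\operatorname{rank}\Lambda$. This is Serre's tensor construction. The family is principal if and only if $\Lambda$ is unimodular. We allow $\Lambda=0$.

\begin{theorem}\label{main}
Let $g\ge6$, and let $\mathcal F$ be a family of dimension $h$ over $\mg$.
\begin{enumerate}
\item[(1)] If $h\le(g+75)3^{g-7}$, then $\mathcal F$ is isogenous to $\J^k\times\mathcal B$ for some $k\ge0$ and some isotrivial family $\mathcal B$.
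\item[(2)] If $h\le3^{g-3}$ and $\mathcal F$ is principal, then
$$\mathcal F\cong(\J\otimes\Lambda)\times B,$$
where $\Lambda$ is a positive definite unimodular lattice and $B$ is a fixed principally polarized abelian variety. Both $\Lambda$ and $B$ are unique up to isomorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
Let $g\ge6$.
\begin{enumerate}
\item[(1)] The conclusion of Theorem \ref{main} (1) fails for a family of dimension $g(3^g-1)$. That of Theorem \ref{main} (2) fails for a principal family of dimension $8(3^g-1)$.
\item[(2)] If $3$ divides $g$, there is a family of dimension $(2g-2)3^g$ that is not isogenous to the product of a power of $\J$ and an isotrivial family over any finite unramified cover of $\mg$.
\end{enumerate}
\end{theorem}

\begin{remark}
The two thresholds therefore have orders of magnitude $g3^g$ and $3^g$. We do not determine their exact values, and we do not treat $g\le5$ or curves with marked points.
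\end{remark}

The positive definite unimodular lattices of rank at most $8$ are the $\Z^k$ and $E_8$. Hence:

\begin{corollary}
Let $g\ge7$. For $h<8g$, every holomorphic map of orbifolds $\mg\to\mathcal A_h$ has the form $\J^k\times B$. For $h=8g$ there is exactly one more, namely $\J\otimes E_8$.
\end{corollary}

\subsection{Proof of Theorem \ref{main}}

Most of the paper is devoted to the following result.

\begin{theorem}\label{key}
Let $g\ge6$, and let $V$ be a nontrivial irreducible $\Q$-subrepresentation of the monodromy representation of a family over $\mg$, of any dimension.
\begin{enumerate}
\item[(1)] If $V$ has finite image, then $\dim V\ge7\cdot3^{g-3}$.
\item[(2)] If $V$ has infinite image, then $V\cong H_\Q$ or $\dim V\ge7(g+75)3^{g-8}$.
\end{enumerate}
\end{theorem}

We deduce Theorem \ref{main} from it. In case (1) we have $2h\le6(g+75)3^{g-8}$, so
$$L_\Q=(H_\Q\otimes\Lambda_\Q)\oplus V_0,\qquad\Lambda_\Q=\Hom_{\M S}(H_\Q,L_\Q),$$
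where $V_0$ has finite monodromy. By the theorem of the fixed part \cite{schmid}, $\Lambda_\Q$ is a Hodge structure of weight $0$ and this is a decomposition of variations. An element of $\Lambda_\C$ of type $(p,-p)$ with $p\ne0$ kills $H^{-1,0}$ or $H^{0,-1}$. It is therefore zero, because $H_\C$ is irreducible. Thus $\Lambda_\Q$ has type $(0,0)$, which proves (1).

In case (2) the same decomposition holds, since $3^{g-3}\le(g+75)3^{g-7}$. Moreover $V_0$ is a trivial representation by Theorem \ref{key} (1). We claim that the image of $\Z[\M S]$ in $\operatorname{End}(H)\times\Z$, under the action on $H\oplus\Z$, is the whole ring.

For a nonseparating curve $c$, the element $t_c-1$ maps to $(\pm\langle c,\cdot\rangle c,0)$. Products of two such elements give $(\langle d,\cdot\rangle c,0)$ for all $c,d\in H$ with $\langle c,d\rangle=\pm1$. Let $c$ be a member of a symplectic basis, and let $c'$ be its partner. Taking $d=c'$, and $d=c'+e$ for each other basis vector $e$, we obtain all matrix units. This proves the claim.

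So $L$ is a module over $\operatorname{End}(H)\times\Z$, and
$$L=(H\otimes\Lambda)\oplus L^{\M S},\qquad\Lambda=\Hom_{\M S}(H,L).$$
By Schur's lemma the two summands are $Q$-orthogonal, and on the first $Q$ is the product of the intersection form and an integral symmetric form on $\Lambda$. The Riemann relations make the latter positive definite. Both summands are unimodular since $L$ is, and the second carries a constant Hodge structure $B$. The formulas for $\Lambda$ and $L^{\M S}$ give the uniqueness. \qed

\subsection{Outline of paper}

Section \ref{prelim} recalls known results and derives three consequences of Hodge theory. In Section \ref{eigen} we show that, for a class of representations which we call tame, each handle contributes a factor $3$ to the dimension. Section \ref{further} refines this count so that it ignores the part on which a subsurface acts trivially. Theorem \ref{key} is proved in Section \ref{dichotomy}. Sections \ref{eigen} and \ref{further} rely on two computations in genus $3$, which are postponed to Section \ref{braid}. Section \ref{examples} proves Theorem \ref{sharp}.

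\subsection*{Notation}
Surfaces are compact, connected and oriented, and mapping classes fix the boundary pointwise. We write $t_c$ both for the Dehn twist along $c$ and for its image under a representation. The surface obtained by cutting $\Sigma$ along a nonseparating curve $c$ is $\Sigma_c$, and $\Sigma\sm P$ denotes the closure of the complement of a subsurface $P$.

A \emph{handle} is a subsurface of genus $1$ with one boundary component. A \emph{block} is a subsurface of genus $3$ with one boundary component. Any two handles, or any two blocks, of $\Sigma$ are equivalent under $\M\Sigma$.

Representations are finite dimensional, and complex unless stated otherwise. A representation is \emph{unitary} if it preserves a positive definite Hermitian form. Composition factors are counted with multiplicity. For a product of two groups, each composition factor is a tensor product $A\otimes M$ of irreducible representations.

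\section{Preliminaries}\label{prelim}

\subsection{Representations of small dimension}

\begin{theorem}[\cite{fh,korkmaz}]\label{small}
If $P$ is a block, every representation of $\M P$ of dimension at most $5$ is trivial. The only nontrivial one of dimension $6$ is the symplectic representation, which is not unitary.
\end{theorem}

\begin{theorem}[\cite{kasahara} for $g\ge7$, \cite{kszz} for $g\ge4$]\label{kas}
A nontrivial representation of $\M S$ of dimension at most $2g+1$ is isomorphic to $H_\C$ or $H_\C\oplus\C$.
\end{theorem}

\subsection{Generalities on mapping class groups}

We use the following facts; see \cite{fm} and \cite[Section 2]{kasahara}. If $\Sigma$ has genus at least $2$, then $\M\Sigma$ is generated by twists along nonseparating curves, and these twists are all conjugate. Any two nonseparating curves are joined by a sequence of curves in which consecutive terms meet once. The abelianization of $\M\Sigma$ is $\Z/10$ in genus $2$ and is trivial in genus at least $3$.

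Consequently, in genus at least $3$, a representation is trivial in each of the following cases:
\begin{itemize}
\item some nonseparating twist acts trivially;
\item $t_a$ and $t_b$ act in the same way for two curves $a,b$ meeting once;
\item all composition factors are trivial, or the group acts by unipotent operators.
\end{itemize}

For a surface of genus $k\ge2$ with at most one boundary component, the \emph{Humphries generators} are the twists along a chain $c_1,\dots,c_{2k}$ and one more curve $c_0$. The curve $c_0$ meets $c_4$ once and misses the others. The curves $c_0,c_1,c_3$ bound a pair of pants with connected complement.

\subsection{Consequences of Hodge theory}

Let $V$ be the monodromy representation of a family over $\mg$, and let $c$ be an essential curve. By the monodromy theorem and the theory of limit Hodge structures \cite{schmid}, $t_c$ is quasi-unipotent, and the logarithm $N_c$ of its unipotent part satisfies $N_c^2=0$. The form $Q(N_cx,y)$ is symmetric and semidefinite, with radical $\ker N_c$. Finally, $\ker N_c/\im N_c$ underlies a polarized variation of type $\{(-1,0),(0,-1)\}$ on the punctured normal bundle of the boundary stratum corresponding to $c$.

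We also use \cite[Proposition 1.13]{deligne}. Each irreducible complex summand of a polarized variation of $\Z$-Hodge structure on a smooth quasi-projective variety carries a polarized complex variation, unique up to a shift of the grading. Its isotypic component is the tensor product of this variation with a constant Hodge structure.

\begin{prop}\label{hodge}
Let $g\ge6$, let $V$ be a $\Q$-subrepresentation of the monodromy representation of a family over $\mg$, and let $P\subset S$ be a block.
\begin{enumerate}
\item[(1)] For each curve $c$, the centralizer of $t_c$ acts on $N_cV$ through a finite group.
\item[(2)] If $A\otimes M$ is a composition factor of $V_\C$ under $\M P\times\M{S\sm P}$, then $A$ or $M$ is unitary.
\item[(3)] If $V$ has infinite image, then some composition factor of $V_\C$ under $\M P$ is not unitary.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $V$ by the sum of the isotypic components that it meets, we may assume that $V$ is the whole monodromy representation.

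(1) The centralizer preserves a lattice and a definite form on $V/\ker N_c\cong N_cV$.

(2) Let $c=\partial P$. By (1), we need only consider the factors of $\ker N_c/\im N_c$. Let $X$ and $X'$ be the moduli spaces of curves of genus $3$ and $g-3$ with a nonzero tangent vector. Their fundamental groups are $\M P$ and $\M{S\sm P}$, and $X\times X'$ maps to the punctured normal bundle of the stratum of $c$. So $A\otimes M$ is a summand of a variation on $X\times X'$ with only two, adjacent, Hodge types.

Restricting to slices shows that $A$ and $M$ carry polarized complex variations. By uniqueness, the variation on $A\otimes M$ is their tensor product, up to a shift. If each of $A$ and $M$ had two Hodge types, the product would have at least three. Hence one of them has a single type, and its flat polarization is definite.

(3) Suppose that all the factors are unitary. Each $\Q$-composition factor of $V$ under $\M P$ then preserves a lattice and a definite form, so it has finite image. Thus a finite index subgroup of $\M P$ acts unipotently. Its image lies in a contractible subgroup of $\Sp(V_\R)$. Therefore the first Chern class $\xi\in H^2(\M S;\Q)$ of the Hodge bundle of the family restricts to zero on $\M P$.

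By Harer \cite{harer}, $H^2(\M S;\Q)$ is spanned by the Hodge class $\lambda$ of $\J$. This class is nonzero on $\M P$, for the following reason. It is nonzero on $\mathcal M_3$, being positive on complete curves, and hence on the universal curve $\mathcal M_{3,1}$. Pulling back further to $X$ kills only the multiples of the vertical Euler class, and that class, unlike $\lambda$, is nonzero on a fibre of $\mathcal M_{3,1}\to\mathcal M_3$. We conclude that $\xi=0$.

Now $\xi$ is represented by the pullback of a K\"ahler form on Siegel space. So the period map of the family is constant along every complete curve in $\mg$. Any two points of $\mg$ lie on a complete curve, because the boundary of the Satake compactification has codimension at least $2$ (see \cite[Chapter 2]{hm}). Hence the family is isotrivial, and $V$ has finite image.
\end{proof}

\section{Eigenvalue and eigenspace}\label{eigen}

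In this section and the next, $\Sigma$ has genus $k\ge3$ and any number of boundary components.

\begin{definition}
A representation $W$ of $\M\Sigma$ is \emph{tame} if all its composition factors under $\M P$ are unitary, for one (equivalently, every) block $P\subset\Sigma$.
\end{definition}

Unitary representations are tame. Tameness passes to subquotients, and to restrictions to subsurfaces of genus at least $3$.

If $W$ is tame and nontrivial, then it is nontrivial on $\M P$, so it has a nontrivial unitary composition factor under $\M P$. A nonseparating twist is diagonalizable and nontrivial on that factor. In particular, \emph{it has an eigenvalue different from $1$ on $W$.}

The next lemma is proved in Section \ref{braid}.

\begin{lemma}\label{two}
Let $T$ be a handle in a block $P$. There is no nonzero unitary representation of $\M P$ whose restriction to $\M T$ is a multiple of a single irreducible representation of dimension $2$.
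\end{lemma}

\begin{prop}\label{handle}
Let $k\ge4$, let $T\subset\Sigma$ be a handle, and let $W$ be a nontrivial tame representation. Let $A_i\otimes M_i$ be those composition factors of $W$ under $\M T\times\M{\Sigma\sm T}$ for which $M_i$ is nontrivial. Then some $A_i$ has dimension at least $2$, and $\sum_i\dim A_i\ge3$.
\end{prop}

\begin{proof}
Choose a nonseparating curve $c$ in $\Sigma\sm T$ and an eigenvalue $\mu\ne1$ of $t_c$. Its generalized eigenspace $E$ is a tame representation of $\M{\Sigma_c}$. It is nontrivial, because $t_c$ is the image of a boundary twist of $\Sigma_c$. Every composition factor of $E$ under $\M T$ is one of the $A_i$, since $t_c$ has no eigenvalue $\mu$ on a factor with trivial second tensorand.

The surface $\Sigma_c$ has genus $k-1\ge3$, so it contains a block $P\supset T$. Let $U$ be a nontrivial unitary composition factor of $E$ under $\M P$. Under $\M T$, it is a direct sum of copies of the $A_i$.

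If all the $A_i$ had dimension $1$, the braid relation would give $t_a=t_b$ on $U$ for curves $a,b\subset T$ meeting once. Then $U$ would be trivial. So some $A_i$ has dimension at least $2$. If $\sum_i\dim A_i=2$, then $U$ contradicts Lemma \ref{two}.
\end{proof}

\begin{corollary}\label{growth}
A nontrivial tame representation of $\M\Sigma$ has dimension at least $7\cdot3^{k-3}$.
\end{corollary}

\begin{proof}
For $k=3$, apply Theorem \ref{small} to a nontrivial unitary composition factor under a block. For $k\ge4$, use Proposition \ref{handle} and induction, noting that each $M_i$ is tame.
\end{proof}

This proves Theorem \ref{key} (1).

\section{Further restriction of composition factors}\label{further}

Three applications of Proposition \ref{handle} show that a block contributes a factor $27$. We need to know that it still does so after the part on which it acts trivially is discarded. The direct count gives only $26$. That value is excluded by the following lemma, also proved in Section \ref{braid}.

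\begin{lemma}\label{twentysix}
Let $T$ be a handle in a block $P$. There is no unitary representation of $\M P$ whose restriction to $\M T$ is $A^{\oplus9}\oplus\C^8$, with $A$ irreducible of dimension $2$ and $\C^8$ trivial.
\end{lemma}

\begin{prop}\label{block}
Let $k\ge6$, let $P\subset\Sigma$ be a block, and let $W$ be a nontrivial tame representation. Then $\sum\dim A\ge27$, where the sum is over the composition factors $A\otimes M$ of $W$ under $\M P\times\M{\Sigma\sm P}$ for which both $A$ and $M$ are nontrivial.
\end{prop}

\begin{proof}
Let $\widetilde U$ be the direct sum of the $A$ over all factors $A\otimes M$ with $M$ nontrivial. This is a unitary representation of $\M P$. Let $U$ be the orthogonal complement of its invariants. We must show that $\dim U\ge27$.

Choose disjoint handles $T_1,T_2,T_3\subset P$, and put $\Sigma^j=\Sigma\sm(T_1\cup\dots\cup T_j)$ for $0\le j\le3$. For a tame representation $M$ of $\M{\Sigma^j}$, let $n(M)$ be the number of its nontrivial composition factors under $\M{\Sigma\sm P}$. By Proposition \ref{handle} and descending induction on $j$,
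\begin{equation}\label{count}
n(M)\ge3^{3-j}\qquad\text{if $M$ is nontrivial.}
\end{equation}
In particular $\dim\widetilde U=n(W)\ge27$. So we may assume that $\widetilde U$ has nonzero invariants.

Consider the composition factors of $W$ under $\M{T_1}\times\dots\times\M{T_j}\times\M{\Sigma^j}$ on which the first $j$ groups act trivially, and let $W_j$ be their direct sum. By our assumption, $W_j$ is a nontrivial tame representation of $\M{\Sigma^j}$.

For $j=1,2,3$, let $U_j\subset\widetilde U$ consist of the vectors that are fixed by $\M{T_i}$ for all $i<j$ and are orthogonal to the invariants of $\M{T_j}$. These subspaces lie in $U$ and are mutually orthogonal. By the Jordan--H\"older theorem,
$$\dim U_j=\sum\dim A\cdot n(M),$$
where the sum is over the factors $A\otimes M$ of $W_{j-1}$ under $\M{T_j}\times\M{\Sigma^j}$ with $A$ and $M$ nontrivial. Proposition \ref{handle} and \eqref{count} give $\dim U_j\ge2\cdot3^{3-j}$. Hence
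$$\dim U\ge18+6+2=26.$$
If equality holds, then the sum for $j=1$ has a single term, with $\dim A=2$ and $n(M)=9$. The restriction of $U$ to $\M{T_1}$ is then $A^{\oplus9}\oplus\C^8$, contradicting Lemma \ref{twentysix}.
\end{proof}

\section{A dichotomy of representations}\label{dichotomy}

We now prove Theorem \ref{key} (2). Let $V$ be as in that statement, and fix a block $P\subset S$. One of the following holds for the composition factors $A\otimes M$ of $V_\C$ under $\M P\times\M{S\sm P}$.
\begin{itemize}
\item[(A)] There is a factor with $A$ not unitary and $M$ nontrivial.
\item[(B)] Whenever $A$ is not unitary, $M$ is trivial.
\end{itemize}
The alternative does not depend on the choice of $P$.

\subsection{The case (A)}

By Proposition \ref{hodge} (2), $M$ is unitary. So $\dim M\ge7\cdot3^{g-6}$ by Corollary \ref{growth}, and $\dim A\ge6$ by Theorem \ref{small}.

Choose disjoint blocks $P_1,\dots,P_m$ with $m=\lfloor g/3\rfloor$, and consider the composition factors of $V_\C$ under $\prod_j\M{P_j}$. For each $i$, those which are non-unitary for $P_i$ and unitary for all the other blocks have total dimension at least $\dim A\cdot\dim M$. These collections are disjoint for different $i$. Hence
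$$\dim V\ge42\lfloor g/3\rfloor3^{g-6}\ge7(g+75)3^{g-8},$$
since $54\lfloor g/3\rfloor\ge g+75$ for $g\ge6$.

\subsection{The case (B)}

Let $V_P$ be the smallest $\M P$-submodule of $V_\C$ such that $V_\C/V_P$ has only unitary composition factors. It is preserved by $\M{S\sm P}$. By Proposition \ref{hodge} (3), $\M P$ acts nontrivially on it.

\begin{lemma}\label{fixed}
The group $\M{S\sm P}$ acts trivially on $V_P$.
\end{lemma}

\begin{proof}
Let $f\in\M{S\sm P}$. The sum of the generalized eigenspaces of $f$ in $V_P$ for eigenvalues other than $1$ is a direct summand of the $\M P$-module $V_P$. By (B), it has only unitary composition factors. It is therefore zero, by minimality of $V_P$. So $\M{S\sm P}$ acts by unipotent operators, and hence trivially.
\end{proof}

Choose a subsurface $R\supset P$ of genus $4$ with one boundary component, and put
$$V_R=\sum_{f\in\M R}fV_P.$$
By Lemma \ref{fixed}, $\M{S\sm R}$ acts trivially on $V_R$. Let $a\subset P$ be a nonseparating curve. We divide into two cases.

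\medskip\noindent
\textbf{(I) The twist $t_a$ is not unipotent on $V_R$.}
Choose $0\ne v\in V_R$ with $t_av=\mu v$ and $\mu\ne1$. Let $E\subset V_\C$ be the generalized $\mu$-eigenspace of $t_a$. It is a representation of $\M{S_a}$. It is tame by (B): for a block disjoint from $a$, the twist $t_a$ acts trivially on every factor that is non-unitary for that block.

Choose disjoint blocks $P_1,\dots,P_m$ in $S\sm R$, with $m=\lfloor(g-4)/3\rfloor$. For $I\subset\{1,\dots,m\}$, let $E_I\subset E$ be the subspace fixed by $\M{P_i}$ for all $i\in I$. This is a tame representation of $\M{S_a\sm\bigcup_{i\in I}P_i}$. It contains $v$, on which a boundary twist acts by $\mu$, so it is nontrivial.

Apply Proposition \ref{block} to $E_I$ successively for the blocks $P_j$ with $j\notin I$. The remaining surface has genus $g-1-3m\ge3$, and we apply Corollary \ref{growth} to it. This shows that the composition factors of $E$ under $\prod_j\M{P_j}$ which are trivial for exactly the blocks indexed by $I$ have total dimension at least
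$$27^{m-|I|}\cdot7\cdot3^{g-4-3m}.$$
Summing over $I$ and using $m\ge(g-6)/3$, we obtain
$$\dim V\ge7\cdot3^{g-4}\Bigl(\frac{28}{27}\Bigr)^m\ge7\cdot3^{g-4}\Bigl(1+\frac m{27}\Bigr)\ge7(g+75)3^{g-8}.$$

\medskip\noindent
\textbf{(II) The twist $t_a$ is unipotent on $V_R$.}
We show that $V\cong H_\Q$. The argument is of the kind used for transvections in \cite{korkmaz,kasahara,kszz}; compare also the order-$2$ unipotent representations of \cite{brevidelli}.

For every nonseparating curve $c\subset R$ we have $t_c=1+N_c$ on $V_R$. For a nonseparating curve $c\subset P$, put $Y_c=N_cV_P$. This is nonzero, since $\M P$ acts nontrivially on $V_P$.

We claim that $\M{S_c}$ acts trivially on $Y_c$. By Proposition \ref{hodge} (1), $\M{R_c}$ acts on $N_cV_R$ through a finite group. Its nonseparating twists act unipotently there, hence trivially. So $\M{R_c}$ fixes $Y_c$ pointwise. The same is true of $\M{S\sm P}$, by Lemma \ref{fixed}. These two groups generate $\M{S_c}$: the two subsurfaces overlap in a handle, and the standard generating curves \cite[Section 2.2]{kasahara} can be placed so that each lies in one of them. This proves the claim.

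Fix an orientation of $a$ and a nonzero vector $y_a\in Y_a$. For any oriented nonseparating curve $c\subset S$, put $y_c=fy_a$, where $f(a)=c$. By the claim this is well defined, and $t_dy_c=y_c$ whenever $d$ is disjoint from $c$.

Let $b\subset P$ meet $a$ once, and orient it so that $b=t_at_b(a)$. Then $y_b=t_at_by_a$ lies in $Y_b$, and expanding this product gives
$$y_b-N_by_a=y_a+N_aN_by_a\in Y_a\cap Y_b.$$
The groups $\M{S_a}$ and $\M{S_b}$ generate $\M S$, as one sees from the Humphries generators with $a=c_1$ and $b=c_2$. Since $V_\C$ has no nonzero invariants, $Y_a\cap Y_b=0$. Hence
$$t_by_a=y_a+y_b,\qquad t_ay_b=y_b-y_a.$$
It follows that $(t_at_b)^3y_a=-y_a$. As $(t_at_b)^3$ reverses $a$, the line $\C y_c$ does not depend on the orientation of $c$.

By conjugation, $t_dy_c\in\C y_c+\C y_d$ whenever $c$ and $d$ are nonseparating and meet at most once. The vectors $y_c$ for the $2g+1$ Humphries curves therefore span a nontrivial subrepresentation of $V_\C$ of dimension at most $2g+1$. By Theorem \ref{kas}, it contains $H_\C$. Thus $\Hom_{\M S}(H_\Q,V)\ne0$, and $V\cong H_\Q$ by irreducibility.

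\medskip
This completes the proof of Theorem \ref{key}, assuming Lemmas \ref{two} and \ref{twentysix}. \qed

\section{Braid and lantern relations in unitary matrices}\label{braid}

Throughout this section $P$ is a block, with Humphries curves $c_0,\dots,c_6$. On an irreducible $2$-dimensional unitary representation $A$ of the mapping class group of a handle, a nonseparating twist has two distinct eigenvalues. Otherwise the two generating twists would be scalars.

\subsection{Proof of Lemma \ref{two}}

Suppose that $U$ is such a representation. We may assume that it is irreducible. Let $\lambda_+$ and $\lambda_-$ be the eigenvalues of a twist on $A$. For each nonseparating curve $c$, write
$$t_c=\alpha+\beta s_c,\qquad\alpha=\frac{\lambda_++\lambda_-}2,\quad\beta=\frac{\lambda_+-\lambda_-}2,\quad s_c^2=1.$$
Put $s_i=s_{c_i}$.

\medskip\noindent
\emph{Step 1: the involutions anticommute.}
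If $a$ and $b$ meet once, then $s_a$ and $s_b$ act on $U$ as multiples of two noncommuting traceless $2\times2$ matrices. So $s_as_b+s_bs_a=2\kappa$ for a scalar $\kappa$, which is independent of the pair. Using this twice, we get
$$s_2s_1s_3=2\kappa(s_3-s_1)+s_1s_3s_2.$$
The same holds with the indices $1$ and $3$ exchanged. Since $s_1s_3=s_3s_1$, we obtain $\kappa(s_1-s_3)=0$. But $s_1\ne s_3$, because $s_4$ commutes with $s_1$ and not with $s_3$. Thus $\kappa=0$.

We can now compute
$$t_at_bt_a=\alpha(\alpha^2+\beta^2)+2\alpha^2\beta s_a+\beta(\alpha^2-\beta^2)s_b.$$
The braid relation gives $\alpha^2+\beta^2=0$, that is, $\lambda_-^2=-\lambda_+^2$.

\medskip\noindent
\emph{Step 2: a relation for pairs of pants.}
The involution $s_0s_1s_3$ commutes with all the $s_i$, so it is $\pm1$ by Schur's lemma. Exchanging $\lambda_+$ and $\lambda_-$ if necessary, we may assume that it is $1$. By conjugation,
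\begin{equation}\label{pants}
s_xs_ys_z=1
\end{equation}
whenever $x,y,z$ bound a pair of pants with connected complement.

Also, if $d_1,\dots,d_r$ are disjoint curves whose union has connected complement, then the $s_{d_i}$ have a common nonzero fixed vector. Indeed, for each $i$ there is a curve that meets $d_i$ once and misses the others. Its involution changes the sign of the eigenvalue of $s_{d_i}$ only.

\medskip\noindent
\emph{Step 3: two lanterns.}
Take a four-holed sphere in $P$ with connected complement. Its lantern relation reads
$$t_{d_1}t_{d_2}t_{d_3}t_{d_4}=t_xt_yt_z.$$
Let $v\ne0$ be fixed by $s_{d_1},s_{d_2},s_{d_3}$. By \eqref{pants}, all seven involutions fix $v$. Hence $\lambda_+^4=\lambda_+^3$. So $\lambda_+=1$ and $\lambda_-^2=-1$.

Next take a two-holed torus in $P$ with connected complement and with boundary curves $d,d'$. Cut it along a nonseparating curve $a$. The lantern relation now reads
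$$t_a^2t_dt_{d'}=t_et_yt_z,$$
where $e$ bounds a handle containing $a$. Each of the triples $(a,d,y)$, $(a,d',y)$ and $(a,d,z)$ bounds a pair of pants with connected complement. Let $v\ne0$ be fixed by $s_a$ and $s_d$. By \eqref{pants}, it is also fixed by $s_y,s_z,s_{d'}$. Since $\lambda_+=1$, we get $t_ev=v$.

On the other hand, $t_e=(t_at_b)^6$, where $b$ meets $a$ once in that handle. The central element $(t_at_b)^3$ acts on $A$ as a scalar, and its determinant is $(\lambda_+\lambda_-)^6$. So $t_e$ acts on $U$ as $(\lambda_+\lambda_-)^6=-1$. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{twentysix}}

Suppose that $U$ is such a representation, so that $\dim U=26$.

If $1$ is not an eigenvalue of a twist on $A$, then $\ker(t_a-1)=\ker(t_b-1)$ whenever $a$ and $b$ meet once. This subspace is then independent of the nonseparating curve, and hence invariant. Its orthogonal complement contradicts Lemma \ref{two}. So the eigenvalues on $A$ are $1$ and some $q\ne1$, and $q$ has multiplicity $9$ on $U$. Since $\M P$ is perfect, taking determinants gives $q^9=1$.

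The twists along $c_1,\dots,c_4$ satisfy the braid relations and $(t-1)(t-q)=0$. They make $U$ a module over the Hecke algebra of the symmetric group $S_5$ with parameter $-q$. This parameter has order $6$ or $18$, which exceeds $5$. So the algebra is semisimple, and its irreducible modules are indexed by the partitions of $5$, with the same dimensions and restriction rules as for $S_5$ \cite{wenzl}. We label them so that all twists act by $1$ on the module $(5)$.

A partition with at least three rows would give a vector on which both $t_{c_1}$ and $t_{c_2}$ act by $q$. There is no such vector in $A^{\oplus9}\oplus\C^8$. The remaining modules are as follows.
$$\begin{array}{c|ccc}
 &(5)&(4,1)&(3,2)\\ \hline
\text{dimension}&1&4&5\\
\dim\ker(t_{c_1}-q)&0&1&2\\
\dim\bigl(\ker(t_{c_1}-q)\cap\ker(t_{c_3}-q)\bigr)&0&0&1
\end{array}$$
Let $n$ be the multiplicity of $(3,2)$. Then that of $(4,1)$ is $9-2n\ge0$, and
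$$26\ge5n+4(9-2n)=36-3n.$$
Hence $n=4$.

Finally, $\ker(t_{c_1}-q)$ is a representation of $\M{P_{c_1}}$, and $t_{c_3}$ has determinant $q^4$ on it. The surface $P_{c_1}$ has genus $2$, so the abelianization of its mapping class group is $\Z/10$. Thus $q^{40}=1$. Together with $q^9=1$ this gives $q=1$, a contradiction. \qed

\section{Crossed homomorphisms and examples}\label{examples}

We prove Theorem \ref{sharp}. Let $\mathcal H$ be the Heisenberg group $(H/3H)\times\F_3$, with product
$$(x,s)(y,t)=(x+y,\;s+t+\langle x,y\rangle).$$
Let $\omega=e^{2\pi i/3}$. The group $\mathcal H\rtimes\Sp(2g,\F_3)$ has the Schr\"odinger--Weil representation $U$, of dimension $3^g$ over $\Q(\omega)$, on which $(0,1)$ acts by $\omega$ \cite{gerardin}. Under $\Sp(2g,\F_3)$, it has an irreducible summand of dimension $(3^g-1)/2$.

\subsection{Proof of Theorem \ref{sharp} (1)}

Regard that summand as a rational representation, and choose in it an invariant lattice $\Lambda$ with an invariant positive definite integral form. Then $\Lambda$ has rank $3^g-1$, and $\M S$ acts on it through a finite group and without invariants.

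With the diagonal action, $H\otimes\Lambda$ defines a family of dimension $g(3^g-1)$. A finite index subgroup acts on it as on a multiple of $H$, so it has no summand with finite monodromy. Moreover $H_\C$ remains irreducible under that subgroup, so
$$\Hom_{\M S}(H,H\otimes\Lambda)=\Lambda^{\M S}=0.$$
Thus the conclusion of Theorem \ref{main} (1) fails.

For a fixed elliptic curve $C$, the family $\mathcal B=C\otimes\Lambda$ has nontrivial finite monodromy. By Zarhin's trick, $(\mathcal B\times\mathcal B^\vee)^4$ has a principal polarization. It has dimension $8(3^g-1)$, and is not of the form given in Theorem \ref{main} (2). \qed

\subsection{Proof of Theorem \ref{sharp} (2)}

Kasahara builds representations from crossed homomorphisms by mapping the mapping class group to a semidirect product. We do the same modulo $3$ and then lift to $\mathcal H$. A related use of Morita's crossed homomorphism with Heisenberg groups appears in \cite{bps}.

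Let $\Gamma$ be the mapping class group of $S$ with a marked point, and let $\pi=\pi_1(S)\subset\Gamma$ be the point-pushing subgroup. Morita \cite{morita1,morita2} constructed a crossed homomorphism $k:\Gamma\to H$ with the following two properties.
\begin{itemize}
\item Its restriction to $\pi$ is $\pm(2g-2)$ times the abelianization.
\item The $2$-cocycle $(f,f')\mapsto\langle k(f),fk(f')\rangle$ represents $\pm\bigl(2g(2-2g)e-e_1\bigr)$ in the torsion-free group $H^2(\Gamma;\Z)$.
\end{itemize}
Here $e$ is the vertical Euler class, and $e_1=12\lambda$ is the first Miller--Morita--Mumford class.

The reduction of this cocycle modulo $3$ is the obstruction to lifting the homomorphism $f\mapsto(k(f),f_*)$ from $(H/3H)\rtimes\Sp(2g,\F_3)$ to $\mathcal H\rtimes\Sp(2g,\F_3)$. It vanishes when $3$ divides $g$. A lift makes $U$ a representation of $\Gamma$ with finite image, that is, a local system with finite monodromy on the universal curve.

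Let $x_i,y_i$ be standard generators of $\pi$. Since $3$ does not divide $2g-2$, all the commutators $[x_i,y_i]$ act on $U$ by the same scalar $\omega^{\pm1}$. Hence $H^0(S;U)=H^2(S;U)=0$, and $H^1(S;U)$ has dimension $2(2g-2)3^g$ over $\Q$. It underlies a polarizable variation of Hodge structure of weight one on $\mg$, because $U$ becomes trivial on a finite unramified cover of each fibre. An invariant lattice in $U$ gives an integral structure. We obtain a family of dimension $(2g-2)3^g$.

Let $c$ bound a block. The holonomy of $U$ along $c$ is $\omega^{\pm3}=1$, and $U$ has no invariants or coinvariants on either side of $c$. By the Mayer--Vietoris sequence and duality, the maps
$$H^1(S;U)\longrightarrow H^1(c;U)\cong U\cong H^0(c;U)\longrightarrow H^1(S;U)$$
are respectively surjective and injective. Let $N\ne0$ be their composite. For all sufficiently divisible $n$, the Picard--Lefschetz formula shows that $t_c^n$ acts on $H^1(S;U)$ as $1\pm nN$. So $t_c$ acts with infinite order.

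On the other hand, $c$ is separating, so a power of $t_c$ acts trivially in the monodromy of any product of a power of $\J$ and an isotrivial family. This difference persists under isogeny and on finite covers, which completes the proof. \qed

\end{document}
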